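\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\Z{{\mathbb Z}} \def\Q{{\mathbb Q}} \def\R{{\mathbb R}} \def\C{{\mathbb C}}
\def\Qb{\overline{\mathbb Q}}
\def\M{{\cal M}} \def\U{{\cal U}}
\def\eps{\varepsilon}
\newcommand{\al}{\boldsymbol{\alpha}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\rk}{rk}

\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}

\begin{document}
\title{Asymptotic formulas for arbitrary decomposable form inequalities.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\small {\bf Abstract.}
We show that the number of integer solutions of a decomposable form inequality $0<|F(x)|\le m$, whenever it is finite for all $m$, is asymptotic to $c\,m^a(\log m)^b$, and we determine $a$ and $b$. No volume is assumed to be finite. We also bound this number independently of the size of the coefficients of $F$.}

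\section{Introduction and description of the problem}

Let $F\in\Z[X_1,\dots,X_n]$ be a decomposable form of degree $d\ge 1$, that is, a product $L_1\cdots L_d$ of nonzero linear forms with algebraic coefficients. Its counting function is
$$N_F(m):=\#\{x\in\Z^n \mid 0<|F(x)|\le m\}.$$
Thue, norm form, discriminant form and index form inequalities are all of this shape. The forms for which $N_F(m)$ is finite for every $m$ were characterized by Schmidt \cite{schmidt} in the case of norm forms, and by Evertse and Gy\H{o}ry \cite{eg88} in general. The problem studied here is to find, for all these forms, the behavior of $N_F(m)$ as $m\to\infty$.

Let $\Vol(F)$ be the volume of $\{x\in\R^n \mid |F(x)|\le 1\}$. For irreducible binary forms of degree $d\ge3$, Mahler \cite{mahler} proved that
\begin{equation}\label{volume}
N_F(m)\sim \Vol(F)\,m^{n/d}.
\end{equation}
Thunder \cite{thunder1,thunder2} extended (\ref{volume}) to the forms of {\it finite type}, whose restrictions to all nonzero rational subspaces have finite volume. For these forms he also proved Schmidt's conjecture that $N_F(m)\ll_{n,d}m^{n/d}$. Liu \cite{liu} gave $p$-adic analogues. More recently Stewart \cite{stewart} treated the forms of {\it essentially finite type}, which may have nontrivial rational zeros.

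All these results require a finite volume. Two other situations are understood. If all the $L_i$ are rational, one can subdivide $\R^n$ into rational cones and use the work of Sargos \cite{sargos} on polynomials with positive coefficients. If the value of $F$ is fixed, the solutions of bounded height were counted by Everest--Gy\H{o}ry \cite{everest} and Evertse--Gy\H{o}ry \cite{eg97}. To our knowledge, the general case has remained open.

A simple example shows that the general answer cannot be read from the real geometry of $F$. Set
\begin{equation}\label{example}
F_D=X\,\big((X+Y)^2-DZ^2\big)\,\big(Y^2-DZ^2\big)^7 .
\end{equation}
The forms $F_1$ and $F_2$ differ by a real change of variables, and $n/d=3/17$. Nevertheless (see Remark 1 in \S 3),
$$N_{F_1}(m)\sim c_1\,m^{1/3},\qquad\qquad N_{F_2}(m)\sim c_2\,m^{1/3}\log m .$$

Our first result, Theorem \ref{th1} (see \S 3), gives an asymptotic formula $c\,m^a(\log m)^b$ for {\it every} $F$ whose counting function is finite. The exponent $a$ depends only on the linear relations between the $L_i$. The exponent $b$ combines the length of a chain of subspaces with the rank of a group of units. We deduce this from Theorem \ref{th2}, which imposes a bound on the height and also applies when there are infinitely many solutions. Theorem \ref{th3} is a bound of the kind conjectured by Schmidt, again without any condition on volumes. Theorem \ref{th4} treats inhomogeneous polynomials.

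As in Thunder's work, we cover the solutions by boxes. In \S 4.1 the number of points in a box is bounded by means of one vertex of the Newton polyhedron of $F$, written in coordinates adapted to the box. The number of boxes is bounded with a theorem of Evertse, Schlickewei and Schmidt, recalled in the Appendix. In \S 4.2 we find the distribution of the solutions on a logarithmic scale, by induction along the fibres of a suitable projection. The four theorems are proved in \S 4.3.

\section{Notation and preliminaries}
\subsection{Notation}
\begin{enumerate}
\item We regard $\Qb$ as a subfield of $\C$, and $h$ is the absolute logarithmic height. If $\xi\ne0$ has degree at most $N$, each of its conjugates $\xi'$ satisfies $\big|\log|\xi'|\big|\le N h(\xi)$.
\item The letter $C$ denotes a positive constant that may change from line to line. Constants may depend on all the fixed data, unless a subscript (as in $\ll_d$) lists what they depend on.
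\item $V$ is a $\Q$-vector space of dimension $n$ and $\Lambda$ is a lattice spanning $V$. Linear forms on $V$ have algebraic coefficients. A subspace of $V_\C$ is {\it rational} (resp.\ {\it real}) if it is defined over $\Q$ (resp.\ $\R$). Rational subspaces are identified with subspaces of $V$. The zeros in $V$ of a nonzero linear form make up a proper rational subspace.
\item A {\it decomposable form on $\Lambda$} is a nonzero product $F=L_1\cdots L_d$ of linear forms which has integer coefficients in a basis of $\Lambda$. If $V=0$, we mean a nonzero integer. The form has {\it full rank} if the $L_i$ have no common zero other than $0$. Since the common kernel is rational, this holds whenever $N_F$ is finite.
\item The {\it cells} of $F$ are the subsets of $\{x\in V_\R \mid F(x)\neq0\}$ on which the vector $(\lfloor\log|L_i(x)|\rfloor)_{i\le d}$ has a given value.
\item For a finite set $\M$ of linear forms, $\Log x:=(\log|M(x)|)_{M\in\M}$.
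\item For $\al\in\Qb^q$ and $J\subset\{1,\dots,q\}$, the vector $\al_J$ is obtained by replacing the coordinates outside $J$ by $0$. Let $A\subset\Qb^q$ be a subspace lying in no coordinate hyperplane. Its {\it components} are the minimal nonempty $J$ such that $\al_J\in A$ for all $\al\in A$. They partition $\{1,\dots,q\}$. Two distinct indices are in the same component if and only if they occur together in a minimal linear relation between the coordinates on $A$ (\cite{oxley}, chap.\ 4). The components of $F$ are those of the image of $V_{\Qb}$ under $(L_1,\dots,L_d)$.
\end{enumerate}

\subsection{Some preliminaries on critical subspaces}
Let $F$ have full rank. For a subspace $U\subset V_\C$, set
$$S(U):=\{i \mid L_i|_U\ne0\},\qquad d(U):=\#S(U),\qquad a(F):=\max_{U\ne0}\frac{\dim U}{d(U)},$$
with $a(F):=0$ if $V=0$. We call $U$ {\it critical} if $\dim U=a(F)\,d(U)$. The next lemma is the usual argument behind Harder--Narasimhan filtrations (compare \cite{fw}).

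\begin{Lemma}\label{critical}
A critical subspace $U$ is the intersection of the kernels of the $L_i$ with $i\notin S(U)$. If $U$ and $U'$ are critical, so are $U+U'$ and $U\cap U'$, and $S(U\cap U')=S(U)\cap S(U')$.
\end{Lemma}
\noindent{\bf Proof:} The function $e(U)=a(F)d(U)-\dim U$ is nonnegative. The intersection of kernels contains $U$ and has the same set $S$, so it equals $U$ when $e(U)=0$. The rest follows from the identity
$$e(U+U')+e(U\cap U')+a(F)\,\#\big((S(U)\cap S(U'))\setminus S(U\cap U')\big)=e(U)+e(U').\quad\diamondsuit$$

Thus the critical subspaces are finite in number and are permuted by ${\rm Gal}(\Qb/\Q)$. There is a largest one, denoted by $W$, and it is rational.

Let $U$ be a rational critical subspace. The product of the $L_i$ with $i\in S(U)$ is proportional to a primitive integral form $G$. By Gauss's lemma and Lemma \ref{critical}, $F_{V/U}:=F/G$ is a decomposable form of full rank on the lattice $\Lambda/(\Lambda\cap U)$ of $V/U$.

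\subsection{Construction of the logarithmic exponent}
\subsubsection{The length $\rho(F)$}
The real critical subspaces are stable under sum and intersection. By the Jordan--H\"older theorem, all maximal chains $0=U_0\subsetneq\dots\subsetneq U_\rho=W$ of such subspaces have the same length. We denote it by $\rho(F)$.

\subsubsection{The unit rank $r(F)$}
Consider the endomorphisms $u$ of $V$ such that $L_i\circ u=\chi_i(u)L_i$ for all $i$, with scalars $\chi_i(u)$. Over $\Qb$ the only constraint on these scalars is that they be constant on each component of $F$. These endomorphisms therefore form a product of number fields, one for each Galois orbit of components.

Let $\U(F)$ be the group of those $u$ with $u\Lambda=\Lambda$. It is the unit group of an order. It preserves $|F|$ and acts freely on $\{F\ne0\}$. Let ${\cal H}\subset\R^d$ be the space of vectors which are constant on each component, take equal values on complex conjugate components, and have sum zero over each Galois orbit of components. By Dirichlet's theorem, the map $u\mapsto(\log|\chi_i(u)|)_i$ on $\U(F)$ has finite kernel, and its image is a lattice spanning ${\cal H}$. We set $r(F):=\dim{\cal H}$.

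\subsubsection{The exponent $b(F)$}
For $V\ne0$ we define
$$\beta(F):=\rho(F)+r(F_{V/W}),\qquad\qquad b(F):=\max_U\ \beta(F|_U)-1,$$
where $U$ runs over the rational subspaces with $F|_U\ne0$ and $a(F|_U)=a(F)$. Since $\rho(F)\le\dim W$ and $r(F_{V/W})\le\dim V/W$, we have $0\le b(F)\le n-1$.

\section{Statement of the main results}
In Theorems \ref{th1}--\ref{th3}, $F$ is a decomposable form of degree $d\ge1$ on $\Z^n$.

\begin{Theorem}\label{th1}
If $N_F(m)$ is finite for all $m$, there exists $c>0$ such that
$$N_F(m)\sim c\,m^{a(F)}(\log m)^{b(F)}\qquad(m\to\infty).$$
If moreover $\Vol(F)<\infty$, then $a(F)=n/d$, $b(F)=0$ and $c=\Vol(F)$.
\end{Theorem}

The first assertion is a consequence of the following result, in which there may be infinitely many solutions.

\begin{Theorem}\label{th2}
Let $F$ have full rank, and let $0<\theta<1$. There exists $c(\theta)>0$ such that
$$\#\{x\in\Z^n \mid 0<|F(x)|\le m,\ \|x\|\le R\}\sim c(\theta)\,m^{a(F)}(\log m)^{b(F)}$$
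as $m,R\to\infty$ with $\log m/\log R\to\theta$.
\end{Theorem}

\begin{Theorem}\label{th3}
If $N_F(m)$ is finite for all $m$, then for all $m\ge1$
$$N_F(m)\ll_{d}\, m^{a(F)}(\log 2m)^{n-1}.$$
\end{Theorem}

\begin{Theorem}\label{th4}
Let $P\in\Z[X_1,\dots,X_n]$ be a product of $d\ge1$ polynomials of degree one over $\Qb$, and let $P_d$ be its homogeneous part of degree $d$. Suppose that $0<|P(x)|\le m$ has finitely many solutions $x\in\Z^n$ for each $m$. Then their number is asymptotic to $c\,m^{a(P_d)}(\log m)^b$ for some $c>0$ and some integer $b\ge0$.
\end{Theorem}

\noindent{\bf Remark 1:} Consider the form (\ref{example}) with $D\in\{1,2\}$. If $0<|F_D|\le m$, then $X\neq0$, and $X$, $Y^2-DZ^2$, $X^2+2XY$ are bounded. So $N_{F_D}$ is finite. The line $E=\{Y=Z=0\}$ has $d(E)=3$. Any other nonzero subspace $U$ has an image of dimension $i\ge1$ in the $(Y,Z)$-plane, whence $\dim U\le2i$ and $d(U)\ge7i$. Thus $a=1/3$, $W=E$ and $\rho=1$. The quotient form $(Y^2-DZ^2)^7$ has $r=D-1$, while forms in at most one variable have $r=0$. Hence $b(F_D)=D-1$.

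\smallskip
\noindent{\bf Remark 2:} The exponent $a(F)$ in Theorem \ref{th3} is optimal for each $F$, by Theorem \ref{th1}. The exponent $n-1$ is attained by $X_1\cdots X_n$.

\smallskip
\noindent{\bf Remark 3:} Our proof gives no error term. For forms of finite type Thunder's results remain more precise, since they include error terms and an upper bound without logarithms.

\section{Proofs}
Theorems \ref{th1}, \ref{th2} and \ref{th4} rest on Proposition \ref{generic} of \S 4.2. Theorem \ref{th3} needs only \S 4.1. Theorems A and B are stated in the Appendix.

\subsection{Points in a cell and the number of cells}
In the next two lemmas, $G=L_1\cdots L_d$ is a decomposable form on $\Lambda$, not necessarily of full rank. If $G(x)\ne0$, set
$$\|u\|_x:=\max_i|L_i(u)/L_i(x)|.$$
Any point $\tilde x$ in the cell of $x$ satisfies $\|\tilde x-x\|_x\le4$.

\begin{Lemma}\label{box}
Let $x\in\Lambda$ with $G(x)\ne0$, let $s\ge0$, and let $U$ be a rational subspace such that $\|\cdot\|_x$ is a norm on $U_\R$. Suppose that $\dim U'\le s\,d(U')$ for all rational $U'\subsetneq U$. Then
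$$\#\{u\in\Lambda\cap U \mid \|u\|_x\le4\}\ll_{n}|G(x)|^s+\Vol\{u\in U_\R \mid \|u\|_x\le1\},$$
where $\Lambda\cap U$ is given covolume $1$. If also $\dim U\le s\,d(U)$, the last term can be omitted.
\end{Lemma}
\noindent{\bf Proof:} Let $\lambda_1\le\dots\le\lambda_j$ be those successive minima of $\Lambda\cap U$ which are at most $1$. By Theorem B, the number of points is $\ll_n(\lambda_1\cdots\lambda_j)^{-1}$. If $j=\dim U$, this is $\ll_n$ the volume, by Minkowski's second theorem.

Let $u_1,\dots,u_j$ be independent lattice vectors realizing these minima, and let $U_l$ be the span of the first $l$. It remains to prove that $(\lambda_1\cdots\lambda_j)^{-1}\le|G(x)|^s$ when $l\le s\,d(U_l)$ for all $l\le j$.

The polynomial $G(x+X_1u_1+\dots+X_ju_j)$ has integer coefficients. Its leading term for the lexicographic order is the product of the leading terms of its linear factors. Exactly $\nu_l:=d(U_l)-d(U_{l-1})$ factors have leading term $L_i(u_l)X_l$, and the remaining factors are the constants $L_i(x)$. The leading coefficient is a nonzero integer, so
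$$1\le|G(x)|\prod_l\lambda_l^{\nu_l}.$$
Put $\tau_l=-\log\lambda_l$ and $\tau_{j+1}=0$. This sequence is nonincreasing, and therefore
$$\sum_l\tau_l=\sum_l l\,(\tau_l-\tau_{l+1})\le s\sum_l d(U_l)(\tau_l-\tau_{l+1})=s\sum_l\nu_l\tau_l\le s\log|G(x)|.\quad\diamondsuit$$

In particular, if $F$ has full rank, $x\in\Lambda$ and $F(x)\neq0$, then
\begin{equation}\label{onecell}
\mbox{the cell of $x$ contains $O_n\big(|F(x)|^{a(F)}\big)$ points of $\Lambda$.}
\end{equation}

For a subgroup $\Gamma\subset\Qb^*$ and $z\ge1$, set $\Gamma(z):=\{\gamma\xi \mid \gamma\in\Gamma,\ \xi\in\Qb^*,\ h(\xi)\le\log2z\}$.

\begin{Lemma}\label{cluster}
{\rm (i)} There is a group $\Gamma$ of rank $O_d(1)$ such that $L_i(x)\in\Gamma(z)$ for all $i$, whenever $x\in\Lambda$ and $0<|G(x)|\le z$.

{\rm (ii)} Let $\Gamma$ have rank at most $g$, and let $A\subset\Qb^q$ be a subspace lying in no coordinate hyperplane. There are $O_{q,g}(1)$ proper subspaces of $A$ with the following property. If $z\geq1$, if $\al,\al'\in A\cap\Gamma(z)^q$ lie in none of them, and if $i,j$ are in the same component of $A$, then
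$$h\big(\alpha_i\alpha_j'/\alpha_j\alpha_i'\big)\ll_{q,g}\log2z .$$
\end{Lemma}
\noindent{\bf Proof:} (i) Rescaling the $L_i$ only adds $d$ generators to $\Gamma$. We may thus assume that they are defined over a number field $\Omega$ of degree at most $d!$. Let $H$ be its class number, ${\mathfrak c}_i$ the fractional ideal generated by $L_i(\Lambda)$, and $\gamma_i$ a generator of ${\mathfrak c}_i^H$. By Gauss's lemma $\prod{\mathfrak c}_i$ is integral. Hence $\zeta:=L_i(x)^H/\gamma_i$ is an algebraic integer dividing $G(x)^H$.

By Dirichlet's theorem, for $N$ large there is a unit $\eps$ of $\Omega$ such that all conjugates of $\zeta^N/\eps$ have modulus at most $(2z)^{HN}$. An $HN$-th root $\xi$ of this number has $h(\xi)\le\log2z$, and $(L_i(x)/\xi)^{HN}=\gamma_i^N\eps$. So we can take for $\Gamma$ the division group of the group generated by the $\gamma_i$ and the units of $\Omega$.

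(ii) Let $i\ne j$. On $A$ there is a relation $\alpha_j=\sum_{l\in J}c_l\alpha_l$ with $i\in J$, all $c_l\ne0$, and the coordinates indexed by $J$ independent on $A$. If $\#J=1$ there is nothing to prove.

Otherwise the vector $\mathbf y=(c_l\alpha_l/\alpha_j)_{l\in J}$ has sum $1$. It is a coordinatewise product $\boldsymbol\gamma*\boldsymbol\xi$, where $\boldsymbol\gamma$ lies in a fixed group of rank $O_{q,g}(1)$ and $h(\boldsymbol\xi)\le2q\log2z$. By Theorem A, either $h(\boldsymbol\gamma)\ll_q h(\boldsymbol\xi)$, or $\mathbf y$ satisfies one of $O_{q,g}(1)$ fixed nontrivial homogeneous linear equations. Each such equation defines a proper subspace of $A$. Outside these subspaces, $h(c_i\alpha_i/\alpha_j)\ll_q\log2z$, and likewise for $\al'$. $\diamondsuit$

\begin{Lemma}\label{reduction}
Let $F$ have full rank, with $V\neq0$. There is a union $Z_F$ of $O_d(1)$ proper rational subspaces with the following properties.

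{\rm (i)} If $x,\tilde x\in\Lambda\setminus Z_F$ and $0<|F(x)|,|F(\tilde x)|\le z$, the vector $(\log|L_i(x)/L_i(\tilde x)|)_i$ is at distance $O_d(\log2z)$ from ${\cal H}$.

{\rm (ii)} Let $\U$ have finite index in $\U(F)$. For each $x\in\Lambda\setminus Z_F$ with $F(x)\ne0$ there is $u\in\U$ with $\|ux\|\ll|F(x)|^C$.
\end{Lemma}
\noindent{\bf Proof:} Apply Lemma \ref{cluster} to the image of $V_{\Qb}$ under $(L_1,\dots,L_d)$, and let $Z_F$ be the set of points of $V$ sent into the exceptional subspaces. The numbers $L_i(x)/L_i(\tilde x)$ lie in a field of degree at most $d!$. So the vector in (i) is constant on each component, up to $O_d(\log2z)$. Complex conjugate factors give equal coordinates.

The product of the factors in a Galois orbit of components is proportional to a primitive integral divisor of $F$. Its values at $x$ and $\tilde x$ have modulus in $[1,z]$, so the corresponding coordinates have sum $O(\log z)$. This proves (i). To obtain (ii), fix $\tilde x$ and use the fact that the image of $\U$ is cocompact in ${\cal H}$. $\diamondsuit$

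\subsection{Distribution on the logarithmic scale}
Throughout \S 4.2, $F$ has full rank and $a=a(F)$.

\begin{Proposition}\label{logscale}
Let $s\ge a$ with $s>0$. Put $\beta=\beta(F)$ if $s=a$, and $\beta=r(F)$ if $s>a$. Let $\M$ be a finite set of nonzero linear forms on $V$. Then there exist:
\begin{enumerate}
\item a finite union $Z$ of proper rational subspaces, containing the zeros in $V$ of $F$ and of each $M\in\M$;
\item a compact convex polytope $\Delta\subset\R^\beta$ with nonempty interior and $0\in\Delta$;
\item a map $\psi:\R^\beta\to\R^{\M}$, each coordinate of which is a maximum of finitely many linear forms;
\item a constant $c>0$,
\end{enumerate}
such that, for every bounded continuous function $\phi$ on $\R^\M$,
\begin{equation}\label{limit}
\lim_{T\to\infty}\ T^{-\beta}\sum_{x\in\Lambda\setminus Z,\ \|x\|\le e^T}\frac{\phi(T^{-1}\Log x)}{|F(x)|^{s}}=c\int_\Delta\phi(\psi(t))\,dt .
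\end{equation}
\end{Proposition}

\begin{Proposition}\label{generic}
Let $V\ne0$. Every finite union of proper rational subspaces is contained in another one, $Z$, such that for $0<\theta<1$
$$\#\{x\in\Lambda\setminus Z \mid 0<|F(x)|\le m,\ \|x\|\le R\}\sim c(\theta)\,m^{a}(\log m)^{\beta(F)-1},$$
with $c(\theta)>0$, as $m,R\to\infty$ and $\log m/\log R\to\theta$.
\end{Proposition}

Here $\R^0$ has mass $1$. Neither statement depends on the choice of the norm. For the first one this follows from the case $\phi=1$, and for the second from monotonicity in $R$. In Proposition \ref{logscale} we are free to enlarge $\M$. We prove it by induction on $\dim V$, the case $V=0$ being trivial.

\subsubsection{Proof of Proposition \ref{logscale} when $s>a$}
Here the sum splits into orbits of units, as in \cite{eg97,everest}. Put $r=r(F)$. Add to $\M$ the $L_i$, and a nonzero form vanishing on each of the subspaces that make up $Z_F$. Choose a subgroup $\U\simeq\Z^r$ of finite index in $\U(F)$ such that the closure $\mathbb T$ of its image under $(\chi_i/|\chi_i|)_i$ is connected.

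Let $\chi$ run over the distinct restrictions of the $\chi_i$ to $\U$, and extend $l_\chi=\log|\chi|$ linearly to $\R^r$. Each $M\in\M$ is a sum of forms $M_\chi$ with $M_\chi\circ u=\chi(u)M_\chi$. Let $Z$ be the union of the zero sets in $V$ of the $M$ and of the nonzero $M_\chi$. Set
$$\Delta:=\{t\in\R^r \mid l_\chi(t)\le1\ \ \forall\chi\},\qquad\psi_M:=\max_{M_\chi\ne0}l_\chi .$$
The polytope $\Delta$ is compact, because the coordinates of a vector of ${\cal H}$ have sum zero.

By Lemma \ref{reduction}, the $\U$-orbits that meet $\Lambda\setminus Z$ have a nonempty set $\Xi$ of representatives with $\|\xi\|\ll|F(\xi)|^C$. For $x\in\Lambda$ with $F(x)\ne0$ we have
\begin{equation}\label{liouville}
\|x\|^{1-d}\ll|L_i(x)|\ll\|x\| .
\end{equation}
So the $\xi\in\Xi$ with $|F(\xi)|\le z$ lie in $O((\log2z)^d)$ cells. By (\ref{onecell}), the series $c:=\sum_{\Xi}|F(\xi)|^{-s}$ converges. It also follows from (\ref{liouville}) that an orbit has $O(T^r)$ points of norm at most $e^T$, uniformly in the orbit. By dominated convergence it suffices to treat one orbit $\U\xi$.

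We have $\log\|u\xi\|=\max_\chi l_\chi(u)+O(1)$. Fix $M\in\M$ and group the characters according to $l_\chi$. This gives
$$M(u\xi)=\sum_l e^{l(u)}P_l(u),\qquad P_l:=\sum_{l_\chi=l}M_\chi(\xi)\,\chi/|\chi|,$$
where $l$ runs over the distinct $l_\chi$ with $M_\chi\ne0$. Since the orbit meets $\Lambda\setminus Z$, $M_\chi\ne0$ implies $M_\chi(\xi)\ne0$. So each $P_l$ is a nonzero trigonometric polynomial on the torus $\mathbb T$, and its zero set has measure zero.

By Weyl's equidistribution theorem, all but $o(T^r)$ of the $u=O(T)$ satisfy $|P_l(u)|\ge1/T$ for every $l$. For all but $o(T^r)$ of them, the numbers $l(u)$ also differ pairwise by at least $\sqrt T$. For the remaining $u$ and large $T$, we have $M(u\xi)\ne0$ and
$$\log|M(u\xi)|=\psi_M(u)+O(\log T)\qquad(M\in\M).$$
In particular $u\xi\notin Z$. Up to $o(1)$, the contribution of the orbit to (\ref{limit}) is thus a Riemann sum for $|F(\xi)|^{-s}\int_\Delta\phi\circ\psi$. $\diamondsuit$

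\subsubsection{The fibres attached to a minimal critical subspace}
From now on $V\ne0$ and $s=a$. Let $E$ be a minimal nonzero critical subspace, and put $p=\dim E$ and $\delta=d(E)$. Thus $p=a\delta$. Let $K$ be the field of definition of $E$ and $k=[K:\Q]$. The letter $\sigma$ runs over the embeddings of $K$, each extended in a fixed way to $\Qb$. The letter $v$ runs over the $\rho_0$ infinite places of $K$, and $k_v=[K_v:\R]$.

\smallskip
$\bullet$ {\it The quotient.} The conjugates $E^\sigma$ are distinct minimal critical subspaces. By Lemma \ref{critical} the sets $S(E^\sigma)$ are disjoint. So the rational critical subspace $W_1:=\sum E^\sigma$ has dimension $ak\delta=kp$, and the sum is direct.

If $U$ is critical and $S(U)$ meets $S(E^\sigma)$, Lemma \ref{critical} gives $U\cap E^\sigma\ne0$, and hence $U\supset E^\sigma$. The critical subspaces of $W_1$ are therefore the partial sums of the $E^\sigma$. Maximal chains of real ones have length $\rho_0$, and the only rational ones are $0$ and $W_1$. In particular, there is $a'\in[0,a)$ such that
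\begin{equation}\label{aprime}
\dim U\le a'd(U)\qquad\mbox{for all rational }U\subsetneq W_1 .
\end{equation}

Let $\ell=(\ell_1,\dots,\ell_\delta)$ be the list of factors indexed by $S(E)$. Put $V'=V/W_1$, let $\Lambda'$ be the image of $\Lambda$, and write
$$F=G\,F',\qquad F'=F_{V/W_1},\qquad G={\rm const}\cdot\prod_{\sigma,i}\ell_i^\sigma .$$
For $U\supset W_1$, exactly $d(U)-d(W_1)$ factors of $F'$ are nonzero on $U/W_1$. So $a(F')<a$ if $W_1=W$. Otherwise $a(F')=a$, and the critical subspaces of $F'$ are the $U/W_1$ with $U\supset W_1$ critical. In both cases, the integer attached to $F'$ and $s=a$ in Proposition \ref{logscale} is
\begin{equation}\label{betaprime}
\beta'=\beta(F)-\rho_0 .
\end{equation}

$\bullet$ {\it Stability.} For $J\subset\{1,\dots,\delta\}$, let $\rk J$ be the rank of the forms $\ell_i|_E$ $(i\in J)$. Then
\begin{equation}\label{stable}
\rk J>a\,\#J\qquad\mbox{if $J$ is nonempty and proper.}
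\end{equation}
This is clear if $\rk J=p$. Otherwise the common kernel of these forms in $E$ is not critical, so $p-\rk J<a(\delta-\#J)$.

Adding (\ref{stable}) for $J$ and for its complement shows that $A_E:=\ell(E_{\Qb})$, which has dimension $p$, has only one component. Hence, for $J$ nonempty and proper, the condition $\ell(x)_J\in A_E$ defines a proper subspace $V_J$ of $V_{\Qb}$.

\smallskip
$\bullet$ {\it Coordinates.} The span of the $\ell_i$ is defined over $K$. It has a $K$-basis $w_1,\dots,w_p,y_1,\dots,y_f$ in which the $w_j$ restrict to a basis of the dual of $E$ and the $y_j$ vanish on $E$. All these forms vanish on the other conjugates of $E$. So the $y_j$ are forms on $V'$, and $x\mapsto(w,x')$ identifies $V$ with $K^p\times V'$, where $x'$ is the image of $x$.

The points of $\Lambda$ above a given $x'\in\Lambda'$ correspond to a translate of the lattice $\Lambda_1=w(\Lambda\cap W_1)$ in $\prod_vK_v^p$. We normalize $dw$ so that $\Lambda_1$ has covolume $1$. With Euclidean norms on the $K_v^p$, we take $\|x\|=\max(\max_v\|w_v\|,\|x'\|)$. Set
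$$t_v=\log\|w_v\|,\qquad Y_v=\max_j\log|y_j(x')|_v,\qquad Q_\sigma=\max_i\log|\ell_i^\sigma(x)|,$$
where $|\cdot|_v$ is the ordinary modulus on $K_v$, and $Y_v=-\infty$ if $f=0$. If $\sigma$ induces $v$, then
\begin{equation}\label{Q}
Q_\sigma=\max(t_v,Y_v)+O(1).
\end{equation}

Add to $\M$ all the $L_i$, all the $y_j^\sigma$, and a nonzero form vanishing on each $V_J$. Call $x\in\Lambda$ {\it admissible} if no form of $\M$ vanishes at $x$. Write each $M\in\M$ as
$$M(x)=\sum_vM_v(w_v)+M'(x'),$$
with $M_v:K_v^p\to\C$ linear over $\R$. Let $\M'$ be the set of the nonzero $M'$. It contains the $y_j^\sigma$ and the factors of $F'$, and we use it to define $\Log x'$.

For $\mu\in\R^{\M'}$ and $t\in\R^{\rho_0}$, define $\Psi(\mu,t)\in\R^\M$ as follows. Its $M$-coordinate is the maximum of $\mu_{M'}$ (if $M'\ne0$) and of the $t_v$ with $M_v\ne0$. Put $\eta_v(\mu)=\max_j\mu_{y_j^\sigma}$ for a fixed $\sigma$ inducing $v$, with $\eta_v=-\infty$ if $f=0$. For $\theta>0$ set
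$$I_\phi(\mu,\theta):=\int_{\Sigma}\phi(\Psi(\mu,t))\,d\varsigma,\qquad\Sigma=\Big\{t \ \Big|\ \eta_v(\mu)\le t_v\le1\ \forall v,\ \ \delta\sum_vk_vt_v=\theta\Big\},$$
where the measure $d\varsigma$ is normalized by $dt=d\varsigma\,d\theta$. For $\theta\le0$ set $I_\phi=0$.

Finally, let $T,z\ge1$, and let $x'\in\Lambda'$ be a point with $\|x'\|\le e^T$ at which no form of $\M'$ vanishes. We define
$$n_\phi(x',z,T):=\sum\phi(T^{-1}\Log x),$$
the sum being over the admissible $x$ above $x'$ with $\|x\|\le e^T$ and $|G(x)|\le z$.

\begin{Lemma}\label{fibre}
{\rm (i)} We have $n_1(x',z,T)\ll z^aT^{\rho_0-1}$, uniformly in $x'$, $z$ and $T$.

{\rm (ii)} There is $\kappa>0$ with the following property. Suppose that, along a sequence, $T\to\infty$, $T^{-1}\Log x'\to\mu$ and $T^{-1}\log z\to\theta>0$, where $\theta\ne\delta k$ and $\theta\ne\delta\sum k_v\eta_v(\mu)$. Then, for bounded continuous $\phi$,
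$$z^{-a}\,T^{1-\rho_0}\,n_\phi(x',z,T)\to\kappa\,I_\phi(\mu,\theta).$$
\end{Lemma}

\noindent{\bf Proof:} Cells and the seminorms $\|\cdot\|_x$ refer to $G$. No constant below depends on $x'$.

\smallskip
{\it Step 1: the number of occupied cells.} If $f=0$, put $\al(x)=\ell(x)$ and $A=A_E$. If $f>0$, put $\al(x)=(\ell(x),1)$, and let $A$ be spanned by $A_E\times\{0\}$ and one vector $\al(x)$ with $x$ above $x'$. In both cases $A$ contains $\al(x)$ for all $x$ above $x'$.

Any subspace of $A$ that contains $\al(x)$ for an admissible $x$ has only one component. Otherwise we would have $\ell(x)_J\in A_E$ for a nonempty $J\subset\{1,\dots,\delta\}$, which is proper if $f=0$. If $J$ is proper this means that $x\in V_J$, and if not it means that all $y_j(x)$ vanish. Both are excluded.

Apply Lemma \ref{cluster} to $A$, then to each exceptional subspace containing the vector of an admissible point, and so on. The points counted by $n_1$ fall into $O(1)$ classes, in each of which the numbers
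\begin{equation}\label{ratios}
\log|\ell_i^\sigma(x)/\ell_j^\sigma(x)|
\end{equation}
vary by $O(\log2z)$. Up to $O(1)$ choices, the cell of $x$ is determined by the integer parts of the numbers (\ref{ratios}), of $\log|G(x)|$, and of $Q_\sigma$ at any $\rho_0-1$ of the places. Since $Q_\sigma\le T+O(1)$ and $|G(x)|\ge1$, we have $Q_\sigma=O(T)$. So these points occupy $O(T^{\rho_0-1}(\log2z)^C)$ cells.

\smallskip
{\it Step 2: volumes.} Let $x\in V_\R$ with $G(x)\neq0$. Let $D(x)$ be the largest of the numbers (\ref{ratios}), and let ${\cal B}_x=\{u\in (W_1)_\R \mid \|u\|_x\le1\}$.

Fix $\sigma$ and number the forms so that $q_i=\log|\ell_i^\sigma(x)|$ is nondecreasing. Let $J_l=\{1,\dots,l\}$, and let $B_\sigma$ be the set of $l$ with $\rk J_l>\rk J_{l-1}$. By partial summation and (\ref{stable}), there is a constant $\eps_0>0$ such that
$$\sum_{l\in B_\sigma}q_l-a\sum_{l\le\delta}q_l=-\sum_{l<\delta}(\rk J_l-al)(q_{l+1}-q_l)\le-\eps_0(q_\delta-q_1).$$
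As $\sigma$ varies, the forms $\ell_l^\sigma$ $(l\in B_\sigma)$ give a basis of the dual of $(W_1)_\C$. Replacing each by its real or its imaginary part, suitably chosen, gives a real basis. Therefore
\begin{equation}\label{vol}
\Vol({\cal B}_x)\ll|G(x)|^a\,e^{-\eps_0D(x)}.
\end{equation}

By Lemma \ref{box} and (\ref{aprime}), the cell of a counted point $x$ contains $O(z^{a'}+\Vol{\cal B}_x)$ lattice points above $x'$. The counted points with a given value of $\lfloor\log|G(x)|\rfloor$ and with $\lfloor D(x)\rfloor=D$ occupy $O(T^{\rho_0-1}(1+D)^C)$ cells, by the description in Step 1. We use this to sum the volumes, and the final bound of Step 1 to sum the terms $z^{a'}$. It follows that the number of counted points with $D(x)\ge D_0$ is
\begin{equation}\label{tail}
\ll T^{\rho_0-1}\big(z^ae^{-\eps_0D_0/2}+z^{a'}(\log2z)^C\big).
\end{equation}
Taking $D_0=0$ proves (i).

Write $w_v=e^{t_v}\omega_v$, so that $dw=\exp(p\sum k_vt_v)\,dt\,d\omega$ for a measure $d\omega$ on the product of the unit spheres. Set
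$$\kappa:=\frac1a\int|G(\omega,0)|^{-a}\,d\omega .$$
This is finite. Indeed, by (\ref{vol}), the cell of a point $x\in(W_1)_\R$ contributes $O(e^{-\eps_0D(x)})$ to the integral of $|G|^{-a}$ over $\{0\le t_v\le1\ \forall v\}$. The points of this set with $\lfloor D(x)\rfloor=D$ lie in $O((1+D)^C)$ cells.

\smallskip
{\it Step 3: the main region.} Fix $0<\eps<1$. In what follows $o(1)$ refers to the sequence in (ii), with $\eps$ fixed. Let ${\cal R}$ be the set of $w$ such that
$$Y_v+\sqrt T\le t_v\le T\ \ \forall v,\qquad|G(\omega,0)|\ge\eps,\qquad\eps z\le|G(w,x')|\le z .$$
We claim that $(O(\eps^{c_0})+o(1))z^aT^{\rho_0-1}$ counted points lie outside ${\cal R}$, for some constant $c_0>0$.

The points with $|G(x)|<\eps z$ are covered by (i). If the first condition holds and the second fails, then $D(x)\ge(k\delta)^{-1}\log(1/\eps)-O(1)$ for large $T$, and (\ref{tail}) applies. By (\ref{tail}) again, it remains to consider the points with $|G(x)|\ge\eps z$, $D(x)\le\log(1/\eps)$, and $t_v<Y_v+\sqrt T$ for some $v$. At that place $Q_\sigma=Y_v+O(\sqrt T)$, by (\ref{Q}). If $\rho_0\ge2$, this saves a factor $\sqrt T$ in the above counts of cells. If $\rho_0=1$, it gives $\log z=\delta kY_v+O(\sqrt T)$, which for large $T$ contradicts the hypothesis on $\theta$. The claim follows.

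\smallskip
{\it Step 4: counting in ${\cal R}$.} On ${\cal R}$ we have
\begin{equation}\label{polar}
|G(w,x')|=(1+o(1))\,e^{\tau}\,|G(\omega,0)|,\qquad\tau:=\delta\sum k_vt_v .
\end{equation}
In particular $\tau=\log z+O(1)$, where the constants now depend on $\eps$. Cut ${\cal R}$ into $O(T^{\rho_0-1})$ pieces according to the integer parts of the $t_v$.

The units of $K$ that preserve $\Lambda_1$ form a subgroup of finite index. Multiplication by a suitable one of them takes a given piece into a ball of radius $O(z^{1/k\delta})$. By Theorem B, the number of points of the fibre in the piece is its volume plus $O(z^{a-1/k\delta})$. The same holds for semialgebraic subsets of the piece of bounded complexity.

For $M\in\M$, let $P_M$ be the maximum of $|M'(x')|$ and of the $e^{t_v}$ with $M_v\ne0$. Consider the subset of a piece where $|M(x)|\le P_M/T$, with $T\geq2$. It is empty if all $M_v$ vanish. Otherwise, choose $v$ with $M_v\ne0$ and $\lfloor t_v\rfloor$ maximal. On the subset we have $P_M\ll e^{t_v}$. So, once the other coordinates are fixed, $w_v$ lies in a slab of width $O(e^{t_v}/T)$. The subset therefore has volume $O(z^a/T)$, and contains $o(z^a)$ points of the fibre.

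Outside these subsets $x$ is admissible, and $T^{-1}\Log x=\Psi(\mu,t/T)+o(1)$ with $t/T$ bounded. Hence the contribution of ${\cal R}$ to $n_\phi$ is
$$\int_{\cal R}\phi(\Psi(\mu,t/T))\,dw+o(z^aT^{\rho_0-1}).$$
Now $dw=e^{a\tau}\,d\varsigma\,d\tau\,d\omega$. For fixed $\tau=\log z+O(1)$, the integral with respect to $d\varsigma$ over $\{Y_v+\sqrt T\le t_v\le T\ \forall v\}$ is $T^{\rho_0-1}(I_\phi(\mu,\theta)+o(1))$. If $\rho_0\ge2$, this holds because the slicing hyperplane is parallel to no facet. If $\rho_0=1$, it holds by the hypothesis on $\theta$. By (\ref{polar}), integrating over $\tau$ and $\omega$ gives
$$z^aT^{\rho_0-1}\Big(I_\phi(\mu,\theta)\,\frac{1-\eps^a}{a}\int_{|G(\omega,0)|\ge\eps}|G(\omega,0)|^{-a}d\omega+o(1)\Big).$$
Letting $\eps\to0$ proves (ii). $\diamondsuit$

\subsubsection{End of the proof of Propositions \ref{logscale} and \ref{generic}}
Apply the induction hypothesis to $F'$, $s=a$ and $\M'$. We obtain $Z'$, $\Delta'$, $\psi'$ and $c'$. Let $Z$ be the union of the inverse image of $Z'$ and of the zero sets in $V$ of the forms of $\M$.

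We use the following standard consequence of the weak convergence (\ref{limit}), namely the extended continuous mapping theorem. Let $f_T$ be uniformly bounded functions on $\{x'\in\Lambda'\setminus Z' \mid \|x'\|\le e^T\}$. Suppose that, for almost all $t'\in\Delta'$, we have $f_T(x')\to f_\infty(\psi'(t'))$ along every sequence with $T\to\infty$ and $T^{-1}\Log x'\to\psi'(t')$. Then
\begin{equation}\label{weak}
T^{-\beta'}\sum_{x'}|F'(x')|^{-a}f_T(x')\to c'\int_{\Delta'}f_\infty(\psi'(t'))\,dt' .
\end{equation}

$\bullet$ For Proposition \ref{logscale}, we sum over the admissible $x$ above $x'$ with $\|x\|\le e^T$ and take
$$f_T(x')=T^{-\rho_0}\sum_x\frac{\phi(T^{-1}\Log x)}{|G(x)|^a}=a\int_0^\infty\frac{n_\phi(x',e^{\theta T},T)}{e^{a\theta T}\,T^{\rho_0-1}}\,d\theta .$$
Since $|G(x)|\ll e^{\delta kT}$, Lemma \ref{fibre}(i) shows that the integrand is $\ll\min(1,e^{-a(\theta-\delta k)})$. By Lemma \ref{fibre}(ii) and dominated convergence, (\ref{weak}) applies with $f_\infty(\mu)=a\kappa\int_0^\infty I_\phi(\mu,\theta)d\theta$. In view of (\ref{betaprime}), we obtain (\ref{limit}) with $c=a\kappa c'$, $\psi(t',t)=\Psi(\psi'(t'),t)$ and
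$$\Delta=\Big\{(t',t) \ \Big|\ t'\in\Delta',\ \ \eta_v(\psi'(t'))\le t_v\le1\ \forall v,\ \ \sum k_vt_v\ge0\Big\}.$$
This is a compact convex polytope containing $0$. It has interior points, obtained by taking $t'$ small in the interior of $\Delta'$ and all $t_v=1/2$. Proposition \ref{logscale} is proved.

\smallskip
$\bullet$ For Proposition \ref{generic}, we include in $\M$ a nonzero form vanishing on each of the given subspaces. Put $T=\log R$ and $z=m/|F'(x')|$. Take $f_T(x')=z^{-a}T^{1-\rho_0}n_1(x',z,T)$ if $z\ge1$, and $f_T(x')=0$ otherwise. The number to be estimated is
$$m^a\,T^{\rho_0-1}\sum_{x'}|F'(x')|^{-a}f_T(x').$$
Let $g(\mu)$ be the sum of the $\mu_L$ over the linear factors $L$ of $F'$, counted with multiplicity. If $T^{-1}\Log x'\to\mu$, then $T^{-1}\log z\to\theta-g(\mu)$. By Lemma \ref{fibre}, $f_T$ is bounded and $f_T(x')\to\kappa I_1(\mu,\theta-g(\mu))$, unless
$$g(\mu)=\theta,\qquad g(\mu)=\theta-\delta k\qquad\mbox{or}\qquad g(\mu)+\delta\sum k_v\eta_v(\mu)=\theta .$$
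For $\mu=\psi'(t')$, each of these equations prescribes a nonzero value for a positively homogeneous, piecewise linear function of $t'$. (The last one cannot hold if $f=0$.) So they hold only on a set of measure zero. By (\ref{weak}), the number divided by $m^aT^{\beta(F)-1}$ tends to
$$\kappa c'\int_{\Delta'}I_1\big(\psi'(t'),\,\theta-g(\psi'(t'))\big)\,dt' .$$
Since $0<\theta<\delta k$, the integrand is positive for $t'$ near $0$. The limit is thus positive, and $T\sim\theta^{-1}\log m$. Proposition \ref{generic} is proved. $\diamondsuit$

\subsection{Proofs of the main results}
{\bf Proof of Theorem \ref{th2}:}\\
Let $U$ be a rational subspace and $Y$ a finite union of proper rational subspaces of $U$. We claim that the number of solutions in $U\setminus Y$ is a finite sum of functions, each asymptotic to a positive multiple of
$$m^{a(F|_{U'})}(\log m)^{\beta(F|_{U'})-1}$$
for some rational $U'\subset U$ with $F|_{U'}\ne0$.

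If $F|_U=0$ the sum is empty. Otherwise, Proposition \ref{generic} for $F|_U$ counts the solutions outside a union $U_1\cup\dots\cup U_l\supset Y$ of proper rational subspaces. The other solutions lie in the disjoint sets $U_j\setminus(Y\cup U_1\cup\dots\cup U_{j-1})$. Each of these is empty or of the same shape in smaller dimension, so the claim follows by induction.

Take $U=V$ and $Y=\emptyset$. Since $a(F|_{U'})\le a(F)$, no term has larger order than $m^{a(F)}(\log m)^{b(F)}$. This order is attained, as one sees by applying Proposition \ref{generic} to a subspace realizing the maximum in the definition of $b(F)$. $\diamondsuit$

\medskip
\noindent{\bf Proof of Theorem \ref{th1}:}\\
Since $N_F$ is finite, $F$ has full rank and $\U(F|_U)$ is finite for every rational $U$ with $F|_U\ne0$. By Lemma \ref{reduction}(ii) and induction on the dimension, $\|x\|\ll|F(x)|^C$ for all $x\in\Z^n$ with $F(x)\ne0$. So the first assertion is Theorem \ref{th2} with $R=m^{C+1}$.

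Suppose now that $\Vol(F)<\infty$, so that $|F|^{-n/d}$ is integrable on the unit sphere. Let $U$ be a nonzero proper real subspace. On the sphere, $|F(x)|\ll{\rm dist}(x,U)^{d-d(U)}$. Integrability forces $\frac nd(d-d(U))<n-\dim U$, that is, $\dim U<\frac nd\,d(U)$. Since $a(F)\ge n/d$, such a $U$ is not critical.

In the notation of \S 4.2.2 it follows that $W_1=V$ and $\rho_0=1$. Hence $a(F)=n/d$ and $b(F)=0$, and proper rational subspaces contribute $o(m^{n/d})$. Moreover $f=0$, $F'$ is constant, and $I_1=1/d$ for $0<\theta<1$. Lemma \ref{fibre} gives
$$c=\frac{\kappa}{d\,|F'|^{a}}=\frac1n\int|F(\omega)|^{-n/d}d\omega=\Vol(F).\quad\diamondsuit$$

\noindent{\bf Proof of Theorem \ref{th3}:}\\
We have $n\le d$, and we argue by induction on $n$. Since $a(F|_U)\le a(F)$, the induction hypothesis takes care of the $O_d(1)$ subspaces that make up $Z_F$. Here ${\cal H}=0$. So, by Lemma \ref{reduction}(i), each $\log|L_i(x)|$ stays in a fixed interval of length $O_d(\log2m)$ as $x$ runs over the other solutions.

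For such an $x$, choose a set $B$ of $n$ indices maximizing $|\det(L_i)_{i\in B}|/\prod_{i\in B}|L_i(x)|$. Write $L_j=\sum_{i\in B}c_{ji}L_i$. By Cramer's rule and maximality, $|c_{ji}L_i(x)|\le|L_j(x)|$ for all $i$ and $j$. Hence for each $j$ there is $i(j)\in B$ such that
$$\log|L_j(x)|=\log|L_{i(j)}(x)|+\log|c_{j,i(j)}|+O_d(1).$$
There are $O_d(1)$ choices for $B$ and the map $i(\cdot)$. Fix them, and fix $l=\lfloor\log|F(x)|\rfloor$. The cell of $x$ is then determined, up to $O_d(1)$ choices, by $n-1$ of the integers $\lfloor\log|L_i(x)|\rfloor$ $(i\in B)$. By (\ref{onecell}) and the inequality $a(F)\ge1/d$, the number of solutions outside $Z_F$ is
$$\ll_d(\log2m)^{n-1}\sum_{0\le l\le\log m}e^{a(F)l}\ll_d m^{a(F)}(\log2m)^{n-1}.\quad\diamondsuit$$

\noindent{\bf Proof of Theorem \ref{th4}:}\\
The finiteness hypothesis implies that $P_d$ has full rank. Let $\tilde P(X_0,\dots,X_n)$ be the homogenization of $P$, and put $F=X_0^j\tilde P$ with $j>(n+1)d$. We must count the solutions of $0<|F|\le m$ with $X_0=1$. A line through $0$ contains at most one of them.

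Let $U$ be a rational subspace of dimension at least $2$ containing such a solution. A subspace on which $X_0\ne0$ has ratio $\dim/d(\cdot)$ at most $(n+1)/j<1/d$, whereas a line in $U\cap\{X_0=0\}$ has ratio at least $1/d$. So $X_0$ vanishes on all critical subspaces of $F|_U$. In particular $a(F)=a(P_d)$.

It follows that $X_0$ passes to every quotient that occurs in the induction of \S 4.2 for $F|_U$, and is constant on the fibres of Lemma \ref{fibre}. On the last quotient $X_0$ is a rational linear factor of the form. The group $\U$ of \S 4.2.1 thus multiplies it by $\pm1$, and in fact fixes it, because $\mathbb T$ is connected. So the condition $X_0=1$ merely selects a subset of $\Xi$. This subset is nonempty, since the lattice points with $X_0=1$ are not covered by finitely many proper linear subspaces. Propositions \ref{logscale} and \ref{generic} therefore hold for $F|_U$ under the condition $X_0=1$, with other positive constants.

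Finally, $\U(F|_U)$ is finite, since otherwise one of its orbits would contain infinitely many solutions with $X_0=1$. The inductions in the proofs of Theorems \ref{th2} and \ref{th1} now apply unchanged. $\diamondsuit$

\section*{Appendix on unit equations and lattice points}
We record here the external results used in \S 4. The first is Theorem 2.1 of \cite{ess}. In it, $h$ is the absolute logarithmic height of an affine vector, and $*$ is the coordinatewise product.

\smallskip
\noindent{\bf Theorem A.}
{\it Let $q\ge2$, and let $\Gamma$ be a subgroup of $(\Qb^*)^q$ of finite rank $g$. Consider the solutions of $y_1+\dots+y_q=1$ of the form $\mathbf y=\boldsymbol\gamma*\boldsymbol\xi$, where $\boldsymbol\gamma\in\Gamma$, $\boldsymbol\xi\in(\Qb^*)^q$ and
$$h(\boldsymbol\xi)\le q^{-1}\exp\big(-(4q)^{3q}\big)\,\big(1+h(\boldsymbol\gamma)\big).$$
They lie in a union of at most $\exp((5q)^{3q}(g+1))$ proper linear subspaces of $\Qb^q$.}

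\smallskip
The second collects two classical facts, for which see \cite{bhw} and \cite{davenport}.

\smallskip
\noindent{\bf Theorem B.}
{\it Let $\Lambda$ be a lattice of covolume $1$ in $\R^N$.

{\rm (i)} If $\lambda_1,\dots,\lambda_N$ are its successive minima for some norm, the number of its points of norm at most $4$ is $\ll_N\prod_i\max(1,\lambda_i^{-1})$.

{\rm (ii)} Let ${\cal S}$ be a semialgebraic set contained in a ball of radius $R\ge1$. Any translate of $\Lambda$ has $\Vol({\cal S})+O(R^{N-1})$ points in ${\cal S}$. The constant depends only on $\Lambda$ and on the number and degrees of the polynomials defining ${\cal S}$.}

\end{document}
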